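\documentclass[12pt,a4paper]{article}
\usepackage{fullpage,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\P{\mathbb P}\def\E{\mathbb E}
\def\cA{\mathcal A}\def\cM{\mathcal M}\def\cO{\mathcal O}
\def\eps{\varepsilon}\def\out{{\rm out}}
\def\proof{\noindent$\Box$ Proof. }
\def\qed{\hfill\rule{.2cm}{.2cm}\par\medskip}

\begin{document}

\title{Large Deviations Analysis without a Stability Assumption:\\ Deadlock Times with No Exponential Rate,\\ and Mather's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether the Freidlin--Wentzell exponents of a randomly perturbed system exist when nothing is assumed about the limit dynamics. We show that they may not. On a torus of any dimension $d\geq258$ we construct a $C^\infty$ drift for which the deadlock (exit) time $\tau^\eps$ has no exponential rate: $\eps\ln\E\tau^\eps$ does not converge. Its invariant measure satisfies no large deviations principle. The same drift answers in the negative Mather's question on the total disconnectedness of the quotient Aubry set of a $C^\infty$ Tonelli Lagrangian, and has a chain recurrent point outside the Aubry set. In the other direction, the invariant measure satisfies a large deviations principle whenever this quotient has zero length, hence for every smooth drift if $d\leq3$. The example is a four-stacks protocol which stores a counter in a Tower of Hanoi.
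\end{abstract}

{\footnotesize
\noindent{\bf Short Title:} Deadlock Times with No Exponential Rate

\noindent{\bf Key words and phrases:} Large deviations, deadlock time, Arrhenius law, quasi-potential, Hamilton--Jacobi equation, Aubry set

\noindent{\bf AMS subject classifications:} Primary 60F10; secondary 37J51, 60J60, 35F21

\tableofcontents}

\section{Introduction}

When several processes draw on a common resource, the deadlock is the exit of a Markov process from a domain. If the allocation rules depend on the current state and the resource is large, this process is a small random perturbation of a differential equation. Maier \cite{Maier} analyzed colliding stacks from this point of view. Comets, Delarue and Schott \cite{CDS} treated any number of stacks in a Markovian environment. Assuming that a single equilibrium attracts the whole domain, they proved the Arrhenius law: the deadlock time grows at an exponential rate, given by the quasi-potential. They also discussed a limit cycle, and left open the uniqueness of the viscosity solution to the associated Hamilton--Jacobi equation. The general theory of Freidlin and Wentzell \cite[Chapter 6]{FW} allows finitely many recurrent classes. It gives the rate of the mean exit time and a large deviations principle (LDP) for the invariant measure. Later refinements, such as the prefactors in \cite{BR,LMN}, concern simple limit dynamics as well. A smooth vector field may however have infinitely many attractors, and one would like to know whether these exponents still exist.

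The question is tied to a problem in Hamiltonian dynamics. A solution of the Hamilton--Jacobi equation is determined by its values on the Aubry set, or rather on a quotient of it, whose points are the recurrent classes of Freidlin and Wentzell. Mather asked whether this quotient is totally disconnected for every $C^\infty$ Tonelli Lagrangian. He proved it in low dimension \cite{M03}, and gave counterexamples of finite smoothness \cite{M04}, related to Whitney's example for Sard's theorem \cite{Wh}. Fathi, Figalli and Rifford \cite{FFR} showed that the quotient has zero length in dimension at most three. They showed the same, in any dimension, for its part coming from fixed or periodic orbits. They also asked whether, for the Lagrangian attached to a vector field, the Aubry set is the chain recurrent set. Generically the quotient is finite \cite{BC}. To our knowledge, both questions have remained open for $C^\infty$ data.

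In this paper we settle the existence of the exponents, together with these two questions. We construct a $C^\infty$ drift whose deadlock time has no exponential rate (Theorem \ref{th:deadlock}) and whose invariant measure satisfies no LDP (Theorem \ref{th:noLDP}). Its quotient Aubry set contains a nontrivial continuum, and its Aubry set is smaller than its chain recurrent set (Theorem \ref{th:mather}). We also prove that the invariant measure can fail to satisfy an LDP only if the quotient has positive length, so that it never does in dimension at most three (Theorem \ref{th:LDP}). We work with the diffusion counterpart of the walk of \cite{CDS}. The dimension $258$ is not optimized, and we say nothing about intermediate dimensions or analytic drifts.

Several ingredients come from elsewhere. The coding of stacks by affine maps is due to Moore \cite{Moore}. Hierarchies whose levels have different reliabilities are in the spirit of G\'acs \cite{Gacs}. Producing non-convergence by alternating two behaviors along a sequence of scales is familiar from zero temperature limits \cite{CH}. The balance equations in Section 3 are those of max-balanced graphs \cite{SS}, used for invariant measures by Puhalskii \cite{Pu}. The new point is that the Tower of Hanoi lets one smooth map protect infinitely many digits against noise at the same time.

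Section 2 introduces the model and Section 3 contains the positive result. The four-stacks model is built in Section 4. Its deadlock time and invariant measure are analyzed in Section 5, and its Aubry set in Section 6. The proofs of three technical statements are postponed to the Appendix (Section 7).

\section{The Model}

Let $\T$ be a flat torus, that is, a product of $d$ circles. We consider
\begin{equation}\label{sde}
dX_t=b(X_t)\,dt+\sqrt\eps\,dB_t ,
\end{equation}
where $B$ is a standard Brownian motion. In the language of \cite{CDS}, $1/\eps$ is the amount of resource and $b$ is the averaged drift. The deadlock time $\tau^\eps$ is the exit time from a domain $G\subset\T$. The unique invariant probability measure is $\pi^\eps$.

\subsection{Main Assumptions}

The only standing hypothesis is the following.

\medskip\noindent{\bf Assumption (A.1).} The vector field $b$ is of class $C^\infty$.

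\medskip\noindent A second assumption, {\bf (A.2)}, is used in Section 3 only.

\subsection{Quasi-Potential and Aubry Set}

On $[0,T]$, the process satisfies an LDP, uniformly in the starting point, with action functional $I_T(\phi)=\frac12\int_0^T|\dot\phi_t-b(\phi_t)|^2dt$, see \cite{FW}. Let $V_T(x,y)$ be the least action of a path from $x$ to $y$ in time $T$. The quasi-potential $V=\inf_{T>0}V_T$ is Lipschitz continuous, satisfies the triangle inequality and vanishes along orbits of $b$. The Aubry set is
$$\cA=\{x:\ \liminf_{T\to\infty}V_T(x,x)=0\}.$$
It is compact and contains the $\omega$-limit set of every orbit. The function $\Delta(x,y)=V(x,y)+V(y,x)$ is a pseudo-distance on $\cA$. The associated compact metric space $\cM$ is the quotient Aubry set, or Mather quotient, of the Tonelli Lagrangian $\frac12|v-b(x)|^2$. We refer to \cite{FFR} for these facts.

We will use the following remark. If $\cO$ is an open neighborhood of $\cA$, then
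\begin{equation}\label{avoid}
\inf\{I_T(\phi):\ \phi\ \hbox{avoids}\ \cO\}\longrightarrow\infty\quad\hbox{as }T\to\infty .
\end{equation}
Otherwise there would be arbitrarily long paths avoiding $\cO$ with arbitrarily small action. A limit of these would be an orbit avoiding $\cO$, although its $\omega$-limit set lies in $\cA$.

\section{Large Deviations Principle}

{\bf Assumption (A.2).} The space $\cM$ has zero one-dimensional Hausdorff measure.

\medskip
By \cite[Theorem 1.1]{FFR}, {\bf (A.1)} implies {\bf (A.2)} when $d\leq3$.

\begin{thm}\label{th:LDP}
Under {\bf (A.1--2)}, $\pi^\eps$ satisfies an LDP with speed $1/\eps$. In particular, this holds for every smooth drift if $d\le3$.
\end{thm}

Since $\T$ is compact, every sequence $\eps\to0$ has a subsequence along which $\pi^\eps$ satisfies an LDP \cite[Lemma 4.1.23]{DZ}. Call its rate function $U$ a limit rate. We have to show that there is only one.

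\begin{lem}\label{lem:balance}
A limit rate $U$ satisfies $\min U=0$ and $U(y)=\min_{x\in\cA}[U(x)+V(x,y)]$. If $\cA$ is the union of two disjoint nonempty compact sets $A_1,A_2$, and
$$U_{12}=\min_{x\in A_1,\,y\in A_2}[U(x)+V(x,y)],\qquad U_{21}=\min_{x\in A_2,\,y\in A_1}[U(x)+V(x,y)],$$
then $U_{12}=U_{21}$.
\end{lem}

\proof Along the subsequence, the stationary process satisfies an LDP with rate $U(\phi_0)+I_T(\phi)$. Hence $U(y)=\min_x[U(x)+V_T(x,y)]$ for every $T$. So $U(y)\leq U(x)+V(x,y)$ for all $x,y$, and $U$ is Lipschitz continuous with minimum $0$. A minimizing path has action at most $\max U$. By \eqref{avoid}, for large $T$ it passes through a point $x'$ as close to $\cA$ as we wish, and $U(y)\geq U(x')+V(x',y)$. This proves the representation of $U$.

Let $\cO_1,\cO_2$ be the $r$-neighborhoods of $A_1,A_2$, with $r$ so small that their closures are disjoint. In the stationary process, passages from $\overline{\cO}_1$ to $\overline{\cO}_2$ alternate with passages in the other direction. So both have the same mean number $\nu^\eps$ per unit time. We have $T\nu^\eps\geq\P\{X_0\in\cO_2,X_T\in\cO_1\}$ for all $T$, whence $\liminf\eps\ln\nu^\eps\geq-U_{21}$.

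Suppose that a passage from $\overline\cO_1$ to $\overline\cO_2$ ends in $[T,T+1]$. Then either the path avoids $\cO_1\cup\cO_2$ on $[0,T]$, or it visits $\overline\cO_1$ and later $\overline\cO_2$ during $[0,T+1]$. For large $T$, by \eqref{avoid} and the LDP, this has probability at most $\exp(-(U_{12}-Cr-o(1))/\eps)$. The number of passages in a unit time has moments of all orders, bounded uniformly in $\eps\leq1$. H\"older's inequality gives $\limsup\eps\ln\nu^\eps\leq-U_{12}+Cr$. Thus $U_{12}\leq U_{21}$, and we conclude by symmetry. \qed

\noindent$\Box$ Proof of Theorem \ref{th:LDP}. Let $U,U'$ be limit rates and $f=U-U'$. Then $|f(x)-f(y)|\leq\Delta(x,y)$, so the compact set $f(\cA)$ is Lebesgue negligible by {\bf (A.2)}. If it is not a point, it has a gap: $\cA=A_1\cup A_2$ with $f\leq s$ on $A_1$, $f\geq s'$ on $A_2$, and $s<s'$. Then
$$U_{12}\leq U'_{12}+s<U'_{21}+s'\leq U_{21},$$
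against Lemma \ref{lem:balance}. So $f$ is constant on $\cA$. By the representation it is constant on $\T$, and it vanishes since both minima are zero. \qed

\section{Four-Stacks Model}

\subsection{Heuristics}

This subsection is not used in the proofs. We want a smooth system which stores a number $\sum a_lk^{-l}$ in such a way that an error of size $r$ changes it by at most $O(r^3)$. A stack coded in $\R^D$ nearly does this, since the symbol at depth $l$ is affected only by errors of size about $16^{-l}$, while $k$ may be as large as $2^D$. But a symbol which is never read can be displaced slowly at no cost, and reading a deep symbol normally buries the leading ones. In the Tower of Hanoi, the $l$-th disk is moved every $2^l$ steps and never has $l$ disks above it. So we write the $l$-th digit on the $l$-th disk.

A tower of finite height can be incremented at its base by a sensor which responds to noise. The sensor is sensitive for some heights and insensitive for others. Depending on $\eps$, typical noise then does or does not drive the counter up before an independent random event sets it back to zero.

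\subsection{The Protocol}

Set $K=20$ and $k=2^{3K}$. Three stacks, the {\it pegs}, are indexed by $\Z/3\Z$ and hold disks and blanks. A {\it disk} is a triple $(p,a,r)$, with a phase $p\in\{\hbox{leave, land}\}$, a digit $a\in\{-1,0,\dots,k\}$ and a carry $r\in\{-1,0,1\}$. The fourth stack, the {\it agenda}, holds signs $\pm1$ and blanks. A finite {\it control} consists of a resting peg $P$, a parity, a mode (load or settle) and an output in $\{-1,0,1\}$. One step goes as follows.
\begin{enumerate}
\item If the parity is odd, the orientation is $o=-1$. If it is even, $o$ is the top symbol of the agenda, which is popped unless it is a blank.
\item If $o$ is a blank, or if the top of peg $P+o$ is a blank, the step is {\it idle}. A blank is then pushed on the agenda and on the two pegs other than $P$.
\item Otherwise the top disk $(p,a,r)$ of peg $P+o$ is moved to peg $P-o$ and receives an input $r'$.

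If $p={}$leave, the disk {\it leaves}: $r'=0$, and $-o$ is pushed on the agenda.

If $p={}$land, the disk {\it lands}: $r'$ is the carry of the top disk of peg $P-o$. If that top is a blank, the step is a {\it beat}: the mode is switched and $r'\in\{0,1\}$ is supplied from outside. A beat with $r'=1$ is a {\it tick}.

Write $a+r'=kr''+a''$ with $0\leq a''<k$. The disk is pushed with the other phase, the digit $a''$ and the carry $r''$.
\item $P$ becomes $P+1$ and the parity is switched. The output becomes $r''$ if the step was odd and not idle, and $0$ otherwise.
\end{enumerate}

A {\it standard configuration of level} $i\geq2$ has even parity, load mode and output $0$. Its resting peg carries, from the top down, the disks $(\hbox{leave},a_l,0)$, $1\leq l\leq i-1$. All other symbols are blanks. Its {\it value} is $\sum_la_lk^{-l}$.

\begin{lem}\label{lem:standard}
Start the protocol from a standard configuration of level $i$.

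{\rm(a)} The pushes, pops, phases and modes do not depend on the digits or on the ticks, and are periodic with period $3\cdot2^{i+1}$. Beats occur exactly every $2^i$ steps. Each stack holds at most $i$ non-blank symbols, and receives a blank at least once in any $2^i$ consecutive steps.

{\rm(b)} If the initial digits are $0$, the outputs are nonnegative. After $n$ ticks their sum is at least $nk^{1-i}-4$.

{\rm(c)} Suppose there is no tick and $0\le a_l<k$ for $l<i-1$. After one period the configuration is standard, with digits in $\{0,\dots,k-1\}$. At most one output was nonzero, and the value plus the total output is conserved.
\end{lem}

The proof is in Subsection \ref{app:order}.

\subsection{Smooth Counterpart}

We code the protocol by a point $y=(q,y^0,\dots,y^3,\ell,\sigma)\in\R\times(\R^{63})^4\times\R^2=\R^{255}$, with the supremum norm.

{\bf Stacks and control.} There are fewer than $2^{63}$ symbols $s$. We code them by distinct points $v(s)\in\{0,1\}^{63}$, the blank by $0$. A register $y^j$ {\it reads} $s$ if $|y^j-v(s)|\leq1/4$. Pushing and popping $s$ are the maps
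$$y^j\mapsto v(s)+y^j/16,\qquad y^j\mapsto16\,(y^j-v(s)).$$
The {\it exact} register of a stack $s_0,s_1,\dots$ is $\sum_n16^{-n}v(s_n)$. The states of the control are coded by distinct integers, which $q$ reads with the same tolerance $1/4$.

{\bf Sensor.} Let $\chi:\R\to[0,1]$ be smooth and $4$-periodic, equal to $1$ on $[-\frac12,\frac12]$ and to $0$ on $[1,3]$. Set
$$\beta(\ell)=\exp\Bigl(-\frac{1+(K-1)\chi(-\ln\ell)}{\ell}\Bigr)\quad(\ell>0),\qquad\beta(\ell)=0\quad(\ell\leq0).$$
This function is $C^\infty$. Let $\psi$ be the time-one map of $\dot\ell=-\ell^2e^{-1/\ell}{\bf1}_{\{\ell>0\}}$. It is smooth and $1$-Lipschitz, and it adds $1$ to $e^{1/\ell}$. Let $h$ be an odd increasing diffeomorphism of $\R$ with $h(\sigma)=2\sigma$ on $[0,\frac14]$, $h(\sigma)>\sigma$ on $(0,1)$ and $h(\sigma)<\sigma$ on $(1,\infty)$. Fix $\delta=e^{-2K}/8$. Then fix $\gamma\in(0,\frac18)$ such that $2\gamma^{2^i-1}\leq\delta2^{-Ki}$ for all $i\geq2$. The sensor is updated by
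$$(\ell,\sigma)\mapsto\begin{cases}(1+\ell/8,\ \sigma)&\hbox{at a beat},\\(\psi(\ell),\ \gamma\sigma-\beta(\ell))&\hbox{at other steps in load mode},\\(\psi(\ell),\ h(\sigma))&\hbox{at other steps in settle mode}.\end{cases}$$
A beat which ends the settle mode is {\it decisive}. A beat is a tick if and only if it is decisive and $\sigma>0$.

{\bf The map.} The point $y$ is {\it legal} if $q$ and the four registers read something, $\ell\in[-1,2]$, $|\sigma|\leq2$, and $|\sigma|\geq1/4$ when the step prescribed by these readings is decisive. The {\it core} is defined in the same way, with tolerance $1/8$, $\ell\in[-\frac12,\frac32]$, $|\sigma|\leq\frac32$, and $|\sigma|\geq1/3$ at decisive steps. It lies in the interior of the legal set. For legal $y$, let $\out(y)$ be the output read by $q$.

The legal set is a finite union of disjoint closed boxes. On each box the rules prescribe one update of the registers and of the sensor, and one new state of the control. We let $q$ undergo an increasing affine contraction into the $1/16$-neighborhood of the new code, using disjoint target intervals for distinct boxes. This defines a map $F$ on the legal set. It is an orientation-preserving embedding near each box, and the boxes have disjoint images. By the disc theorem \cite[Chapter 8, \S3]{Hirsch}, $F$ extends to a diffeomorphism of $\R^{255}$ joined to the identity by a compactly supported smooth isotopy. We regard $\R^{255}$ as a large torus containing this support.

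A {\it run} is a finite sequence of legal points whose {\it errors} $e_t=y_{t+1}-F(y_t)$ satisfy $|e_t|<\delta$. A level $i$ is {\it keen} if $\chi(\ln x)=1$ whenever $|x-i\ln2|\leq2$. It is {\it dull} if $\chi(\ln x)=0$ for all such $x$. (We apply these words to $i\geq3$ only.) Set
$$\delta_i=\delta\,32^{-i},\qquad\eta_i=\begin{cases}\delta_i&\hbox{if $i$ is dull},\\\delta\,2^{-Ki}&\hbox{otherwise},\end{cases}\qquad w(r)=\sum_{i\geq1}k^{1-i}{\bf1}_{\{r\geq\eta_i\}}.$$
Since $k=2^{3K}$, we have $w(r)\leq C\min(r^3,1)\leq Cr^2$. The following estimate is the heart of the paper. It holds whatever the initial point and the length of the run.

\begin{prop}\label{prop:count}
Every run satisfies $\ \sum_t\out(y_t)\leq21+20\sum_tw(|e_t|)$.
\end{prop}

The proof is in Subsection \ref{app:count}.

\subsection{The Vector Field}

We add a clock $\theta\in\R/\Z$, a variable $z\in\R/\Z$ and a load $u\in\R/4M\Z$, where $M$ is a large integer. This gives a torus $\T$ of dimension $258$, with points $x=(\theta,y,z,u)$. {\it From now on, the constants $c,C$ depend neither on $\eps$ nor on $M$.}

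Choose the following smooth functions.
\begin{itemize}
\item $Y_\theta(y)$ vanishes for $\theta\notin(\frac14,\frac12)$, and $\dot y=Y_\theta(y)$ carries $y$ to $F(y)$ as $\theta$ goes from $0$ to $1$.
\item $\alpha\geq0$ is $1$-periodic, is supported in $(0,\frac14)$ and has integral $1$.
\item $\rho:\R/\Z\to[0,1]$ vanishes exactly on $[-\frac1{16},\frac1{16}]$.
\item $\varphi(y,z)\in[0,1]$ equals $1$ if $y$ is in the core and $|z|\leq\frac18$. Its support is contained in the interior of the set where $y$ is legal and $z\notin[\frac14,\frac34]$.
\end{itemize}
Set $\Phi(y,z)=\varphi(y,z)\,(\out(y)+21)-21$, and
$$g(x)=\alpha(\theta)\,\Phi(y,z)-\alpha(\theta-\tfrac14)\sin(2\pi u).$$
Thus the load adds up the outputs, is penalized by $21$ for an illegal state or for $z$ near $\frac12$, and is then pulled towards the nearest integer. The drift $b$ is
\begin{equation}\label{drift}
\dot\theta=1,\qquad\dot y=Y_\theta(y),\qquad\dot z=M^{-2}\rho(z),\qquad\dot u=\zeta(u)\,g(x)+(1-\zeta(u))\,g_0(u).
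\end{equation}
Here $\zeta\in[0,1]$ is smooth, equals $1$ on $[0,M]$ and vanishes outside $(-\frac12,M+\frac12)$. The smooth function $g_0\in[-1,1]$ equals $1$ on $[-2M+1,0]$ and $-1$ on $[M,2M-1]$. The domain is
$$G=\{-M<u<M+1\},$$
and $b$ points strictly inward on $\partial G$. For $d>258$ we add circles with zero drift, which changes nothing below.

Consider a solution of $x_t=x_0+\int_0^tb(x_s)ds+W_t$, with $W$ continuous. Let $\omega_n$ be the oscillation of $W$ on $[n,n+1]$. A {\it crossing} is a time at which the lifted clock reaches a new integer for the first time.

\begin{lem}\label{lem:path}
There are constants $C$ and $\omega_*\in(0,\frac14)$ such that the following holds for large $M$. Call $[n,n+1]$ calm if $\omega_n<\omega_*$, and set $f(r)=w(Cr)+r^2{\bf1}_{\{r\geq\omega_*\}}$.

{\rm(i)} If $u\in[0,M]$ on $[s,t]$, then $u_t-u_s\leq C+C\sum f(\omega_n)$, the sum being over the unit intervals which meet $[s,t]$. If $u\in[-M,-1]$ on $[s,t]$, the same bound holds for $u_s-u_t$.

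{\rm(ii)} If $|u|\leq M$ and $z\in[\frac13,\frac23]$ during $3M$ consecutive calm intervals, then $u$ visits $[-1,0]$ during them.

{\rm(iii)} Consider a calm stretch on which $|z|\leq\frac1{16}$, and on which $y$ is in the core with $\out(y)\ge0$ at every crossing. Suppose $|u-1|\leq\frac18$ at the first crossing. Until $u$ hits $M$, its value at each crossing is within $\frac18$ of $1$ plus the sum of the outputs at the earlier crossings.
\end{lem}

\proof On a stretch of calm intervals with $u\in[0,M]$, let $t_n$ be the successive crossings, counted from the start of the stretch, and let $y_n,z_n,u_n$ be the values there. We compare the solution with the flow in which $\dot u=g$ for all real $u$. Let $\bar\omega_n$ be the largest oscillation among the unit intervals met by $[t_n,t_{n+1}]$. By Gronwall's lemma, for small $\omega_*$ we have $\frac12\leq t_{n+1}-t_n\leq\frac32$, and the solution stays within $C\bar\omega_n<\delta$ of the flow issued from $x_{t_n}$. The same bound holds between $x_{t_{n+1}}$ and the time-one image of $x_{t_n}$.

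The time-one map sends $y_n$ to $F(y_n)$ and $u_n$ to $H(u_n+\bar\Phi_n)$, where $\bar\Phi_n$ is an average of $\Phi(y_n,z)$ over values of $z$ within $M^{-2}$ of $z_n$. The map $H$ is increasing, commutes with integer translations, and sends $[-\frac18,\frac18]$ into $[-\frac1{16},\frac1{16}]$. So, if $m$ is an integer and $u_n\leq m+\frac18$, then
$$u_{n+1}\leq\begin{cases}m+\out(y_n)+\frac18&\hbox{if $y_n$ is legal},\\m-21+\frac18&\hbox{if $y_n$ is illegal or $z_n\in[\frac13,\frac23]$}.\end{cases}$$
Under the assumptions of (iii), $\bar\Phi_n=\out(y_n)$ and the matching lower bound holds too. In particular $u$ stays positive, and (iii) follows.

The legal $y_n$ form runs, each of which, except perhaps the last, is followed by an illegal point. That point cancels the constant $21$ in Proposition \ref{prop:count}. Hence $u$ gains at most $C+20\sum_nw(C\bar\omega_n)$ on the stretch, and each unit interval is met by a bounded number of steps. On an interval which is not calm, $u$ gains at most $C+\omega_n\leq C'\omega_n^2$. There is at most one more calm stretch than there are such intervals. This proves the first part of (i). On $[-M,-1]$ the drift of $u$ is $1$, so that $u_s-u_t\leq2+\sum(\omega_n-1)^+$, which gives the second part.

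In (ii), if $u$ stayed in $[0,M]$ it would lose $21$ at each of at least $2M-2$ crossings. If it stayed in $[-M,-1]$ it would gain at least $\frac34\cdot3M$. Both are impossible. \qed

\section{Analysis of the Deadlock Phenomenon}

\begin{thm}\label{th:deadlock}
Let $d\geq258$ and let $M$ be large. For the smooth drift \eqref{drift}, there are numbers $0<a<a'$ and sequences $\eps_n\to0$, $\eps'_n\to0$ such that
$$\sup_{x\in G}\E_x\tau^{\eps_n}\leq e^{a/\eps_n},\qquad\inf_{x:\,-1\leq u\leq0}\P_x\bigl\{\tau^{\eps'_n}>e^{a'/\eps'_n}\bigr\}\longrightarrow1.$$
For these starting points, $\eps\ln\E_x\tau^\eps$ has no limit, and $\eps\ln\tau^\eps$ has no limit in law. The ratio $a'/a$ can be made arbitrarily large.
\end{thm}

\begin{thm}\label{th:noLDP}
For the same drift, $\pi^\eps$ satisfies no LDP with speed $1/\eps$.
\end{thm}

The two sequences are
$$\eps_n=2^{-2Ki_n}\ \hbox{ with }\ i_n=\lfloor e^{4n}/\ln2\rfloor,\qquad\ln(1/\eps'_n)=4Ke^{4n+6/5}.$$
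For large $n$, the level $i_n$ is keen. Writing $\Lambda=\log_2(1/\eps'_n)$, all the levels in $[\Lambda/4K,\Lambda/K]$ are dull, because $6/5+\ln4<3$.

\subsection{Slow Deadlock}

Let $\tau'\leq\tau^\eps$ be the exit time from $\{-M<u<M-1\}$.

\begin{lem}\label{lem:slow}
There is $c_0>0$ such that, for large $M$ and $\eps=\eps'_n$ with $n$ large,
$$\P_x\{\tau'\leq t\}\leq(1+t)\,e^{-c_0M/\eps}\qquad\hbox{for all $t\geq0$ and all $x$ with $-1\leq u\leq0$}.$$
\end{lem}

\proof Use Lemma \ref{lem:path} with $W=\sqrt\eps B$. For $i\leq\Lambda/4K$ we have $\eta_i\geq\delta2^{-Ki}\geq\delta\eps^{1/4}$. For $\Lambda/4K\leq i\leq\Lambda/K$ we have $\eta_i=\delta32^{-i}\geq\delta\eps^{1/4}$. The remaining levels contribute at most $2k\eps^3$ to $w$. Therefore
$$f(r)\leq C\eps^3+Cr^2{\bf1}_{\{r\geq c\eps^{1/4}\}}.$$
The $\omega_n$ are independent, with $\P\{\omega_n>r\}\leq Ce^{-cr^2/\eps}$. So, for a small constant $c_1$,
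$$\E\exp\bigl(c_1\eps^{-1}\omega_n^2{\bf1}_{\{\omega_n\geq c\eps^{1/4}\}}\bigr)\leq1+C\exp(-c\eps^{-1/2}).$$
Cut time into blocks of length $T=\lceil\eps^{-5/2}\rceil$. Since $T\eps^3\to0$, Chebyshev's inequality gives, for a sum over two consecutive blocks,
\begin{equation}\label{energy}
\P\Bigl\{\sum f(\omega_n)\geq R\Bigr\}\leq2e^{-c(R-1)/\eps}.
\end{equation}

A {\it window} is a stretch of $3M$ calm intervals on which $z\in[\frac13,\frac23]$. The drift of $z$ is nonnegative, so from any position $z$ hits $\frac12$ within time $1/\eps$ with probability at least $c$. With probability tending to one, a window then starts at the next integer time. By the Markov property, a given block contains no window with probability at most $\exp(-c\eps^{-3/2})$.

Suppose that $\tau'$ falls in a given block. Suppose also that this is the first block, or that the previous block contains a window. By Lemma \ref{lem:path}(ii), $u$ visits $[-1,0]$ in one of these two blocks before $\tau'$. It then climbs from $0$ to $M-1$, or descends from $-1$ to $-M$. By Lemma \ref{lem:path}(i), the event in \eqref{energy} occurs with $R=(M-1-C)/C$. Summing over the blocks completes the proof. \qed

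\subsection{Fast Deadlock}

\begin{lem}\label{lem:steer}
There is $a_0$, independent of $M$, such that for small $\eps$, all $x\in\T$ and all $x'\in\T$ with $|u(x')|\leq1$,
$$\P_x\bigl\{|X_t-x'|\leq\eps^{1/4}\hbox{ for some }t\leq8M\bigr\}\geq e^{-a_0/\eps}.$$
\end{lem}

\proof The drift is bounded independently of $M$. So any displacement of $(\theta,y,z)$, together with a displacement of $u$ by at most $2$, can be made in unit time with action at most $C$. We use such moves to cross the zones near $u=2M$ and $u=M$, and we follow the flow where $\dot u=\pm1$. If $u\in[0,M]$, we move $z$ to $\frac12$ and follow the flow, which brings $u$ down to $0$ by Lemma \ref{lem:path}(ii) with $W=0$. Thus every $x$ is joined to $\{|u|\leq1\}$ by a path of action at most $C$ and duration at most $7M$. By the uniform LDP, $X$ reaches $\{|u|\leq2\}$ in this time with probability at least $e^{-C/\eps}$.

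From there, consider the law of the straight segment to $x'$, run in unit time, plus $\sqrt\eps B$. By Girsanov's formula it has relative entropy at most $C/\eps$ with respect to the law of $X$. It gives probability close to one to $\{|X_1-x'|\leq\eps^{1/4}\}$. So this event has probability at least $e^{-C/\eps}$ for $X$. \qed

Let $i=i_n$. Let $y^*$ code the standard configuration of level $i$ with zero digits, with exact registers, $\ell=1$ and $\sigma=0$. The next lemma, proved in Subsection \ref{app:keen}, says that typical noise runs the counter.

\begin{lem}\label{lem:keen}
Let $\eps=\eps_n$. Start at $\theta=0$, with $|y-y^*|\leq\eps^{1/5}$. There is a constant $C$ such that, for $N=\lceil CM(2k)^i\rceil$, the following event has probability tending to one, uniformly in the starting point. At the first $N$ crossings $y$ is in the core, the outputs are nonnegative, and their sum is at least $M$.
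\end{lem}

\noindent$\Box$ Proof of Theorem \ref{th:deadlock}. Let $\eps=\eps_n$. Note that $N=O(\eps^{-61/40})$. By Lemma \ref{lem:steer}, with probability at least $e^{-a_0/\eps}$ the process comes within $\eps^{1/4}$ of $(\theta,y,z,u)=(\frac34,y^*,0,1)$. With probability tending to one, at the next crossing we have $|y-y^*|\leq\eps^{1/5}$, $|z|\leq\frac1{32}$ and $|u-1|\leq\frac18$.

The event of Lemma \ref{lem:keen} depends only on $(\theta,y)$, which is independent of $z$. The variable $z$, a Brownian motion on $[-\frac1{16},\frac1{16}]$, stays in that interval for time $2N$ with probability at least $c\,e^{-C\eps N}=e^{-o(1/\eps)}$. The probability that some unit interval in this time is not calm is at most $CNe^{-c/\eps}$, which is much smaller. By Lemma \ref{lem:path}(iii), $u$ therefore reaches $M$ with probability $e^{-o(1/\eps)}$. From there, a path of action at most $C$ spends a unit time well inside $S=\{M\leq u\leq M+1\}$ and then leaves $\overline G$. So there is $a\ge a_0$, independent of $M$, such that for large $n$
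\begin{equation}\label{fast}
\inf_{x\in\T}\P_x\bigl\{\hbox{$X$ spends a unit time in $S$ and then leaves $G$, before time }\eps^{-2}\bigr\}\geq e^{-(a-1)/\eps}.
\end{equation}
The Markov property gives $\sup_x\E_x\tau^\eps\leq\eps^{-2}e^{(a-1)/\eps}\leq e^{a/\eps}$. Lemma \ref{lem:slow} gives the second assertion with $a'=c_0M/2$. It remains to take $M$ large. \qed

\noindent$\Box$ Proof of Theorem \ref{th:noLDP}. Along $\eps_n$, \eqref{fast} and stationarity give $\pi^\eps(S)\geq e^{-a/\eps}$. Let $\cO=\{M-1<u<M+2\}\supset S$. Along $\eps'_n$, take $t=e^{(a+1)/\eps}$. By Lemma \ref{lem:steer}, the probability of not visiting $\{-1\leq u\leq0\}$ before $t$ is superexponentially small. Lemma \ref{lem:slow} then gives $\pi^\eps(\cO)\leq3e^{(a+1-c_0M)/\eps}$. A rate function $U$ would satisfy
$$c_0M-a-1\leq\inf_{\cO}U\leq\inf_SU\leq a,$$
which is false for large $M$. \qed

\section{Mather's Problem}

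By Theorems \ref{th:LDP} and \ref{th:noLDP}, the Mather quotient of our drift has positive length. More is true.

\begin{thm}\label{th:mather}
Let $d\geq258$, and let $b$ be the drift \eqref{drift} with $M$ large.

{\rm(i)} The Mather quotient of the $C^\infty$ Tonelli Lagrangian $\frac12|v-b(x)|^2$ is not totally disconnected.

{\rm(ii)} The flow of $b$ has a chain recurrent point which is not in the Aubry set.
\end{thm}

\proof {\it First Step. A barrier.} For a path $\phi$, put $W_t=\int_0^t(\dot\phi_s-b(\phi_s))ds$. Then $\sum\omega_n^2\leq2I_T(\phi)$. A path from $\{|u|\leq1\}$ to $\{u=M-1\}$ climbs from $1$ to $M-1$ or descends from $-1$ to $-M$. Since $f(r)\leq Cr^2$, Lemma \ref{lem:path}(i) gives, for large $M$,
\begin{equation}\label{barrier}
V(x,x')\geq1\qquad\hbox{whenever }|u(x)|\leq1\hbox{ and }u(x')=M-1.
\end{equation}

{\it Second Step. Periodic orbits.} Fix a large level $i$, and let $m\in k^{1-i}\Z\cap[0,M-1]$. Take $z=0$, $u=\lfloor m\rfloor$, and the exact registers of the standard configuration of level $i$ with digits in $\{0,\dots,k-1\}$ and value $m-\lfloor m\rfloor$. If there is no tick, these data are periodic and the outputs vanish, by Lemma \ref{lem:standard}. The variable $q$ is contracted over a period, so it has a periodic solution.

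The period map of the sensor sends $[0,\frac32]\times[-\frac54,0]$ continuously into itself, so it has a fixed point, which we choose independently of $m$. By \eqref{bias} below, each settle period then starts from $\sigma\leq-8\eta_i$. For large $i$, its $2^i-1$ steps bring $\sigma$ below $-\frac13$. So there is indeed no tick, and we have found a periodic orbit $\Gamma^i_m$ of $b$ with $y$ in the core at each crossing. It lies in $\cA$ and defines one point of $\cM$.

{\it Third Step. Cheap transitions.} In the standard configuration, the last disk lies under $i-2$ others. Changing its digit by $\pm1$ displaces $y$ by at most $16^{2-i}$. This can be done while $\theta\in[\frac12,1]$, with action at most $C16^{-2i}$. By Lemma \ref{lem:standard}(a,c), the orbit which follows has the same sensor and converges to $\Gamma^i_{m\pm k^{1-i}}$, provided that $m\pm k^{1-i}\in[0,M-1]$. Hence
$$\Delta(\Gamma^i_m,\Gamma^i_{m+k^{1-i}})\leq C16^{-2i}.$$
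Along a subsequence, points of $\Gamma^i_0$ and of $\Gamma^i_{M-1}$ converge to points $x,x'\in\cA$. By \eqref{barrier}, $\Delta(x,x')\geq1$. But for every $\eta>0$, $x$ and $x'$ are joined in $\cM$ by a finite chain with steps less than $\eta$. In a compact metric space, two such points lie in the same connected component. This proves (i).

{\it Fourth Step. Chain recurrence.} Let $x_i$ be a point of $\Gamma^i_{M-1}$ in which $z$ has been replaced by $\frac1{10}$. In the past, its orbit converges to the copy of $\Gamma^i_{M-1}$ at $z=\frac1{16}$. In the future, $(\theta,y)$ remains periodic and $z$ makes one turn, converging to $-\frac1{16}$. Since $\Phi\leq0$ along this orbit, $u$ stays in $[-\frac12,M-1]$. The variable $z$ spends a time at least $M^2/3$ in $[\frac13,\frac23]$. By Lemma \ref{lem:path}(ii), $u$ visits $[-\frac12,0]$ before a time $t_1$ independent of $i$. Once $z$ is back in $[-\frac18,\frac18]$, we have $\Phi=0$, and $u$ converges to an integer or a half-integer of $[0,M-1]$.

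Arbitrarily small jumps move $z$ inside $[-\frac1{16},\frac1{16}]$ and move $u$ off the half-integers. So they lead to some $\Gamma^i_m$, and also from $\Gamma^i_{M-1}$ to $x_i$. By the third step, jumps of size $C16^{-i}$ lead from $\Gamma^i_m$ to $\Gamma^i_{M-1}$. The orbit segments between the jumps can be taken arbitrarily long. Hence any accumulation point $x$ of $(x_i)$ is chain recurrent.

We have $u(x)=M-1$, and the orbit of $x$ visits $\{-\frac12\leq u\leq0\}$ by time $t_1$. A long loop at $x$ with small action follows this orbit up to $t_1$, so it visits $\{|u|\leq1\}$. By \eqref{barrier}, its action is at least $1$. Thus $x\notin\cA$. \qed

\section{Appendix A}

\subsection{The Hierarchy of Disks and Proof of Lemma \ref{lem:standard}}\label{app:order}

In a run, $q$ always reads the control written at the previous step. The stacks may be misread, but only as the next lemma allows.

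\begin{lem}\label{lem:store}
In a run, let a symbol $s$ be pushed at some step and be on top of its stack at most $2^i$ steps later. Suppose that in between the errors are less than $\delta_i$, and that the only operations on this stack are pushes of other symbols and pops of them. Suppose also that these symbols are read as they were written, and that at most $i-1$ of them are present at once. Then $s$ is read as it was written.
\end{lem}

\proof Let $y^-$ be the register just before the push. It is legal or comes from popping a legal register, so $|y^-|\leq4$. The intermediate pushes and pops cancel. The register thus equals $v(s)+y^-/16$ plus at most $2^i$ errors, each multiplied by at most $16^{i-1}$. It is within $\frac14+\frac\delta{16}$ of $v(s)$, so it cannot read another symbol. \qed

Let $o_i=(-1)^i$. We say that an interval of steps has {\it order} $i$ if it carries an arithmetic progression of {\it $i$-times} with difference $2^{i-1}$, alternately called {\it forced} and {\it free}, with the following properties.
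\begin{itemize}
\item[(R1)] At each $i$-time, the resting peg $P$ has on top $i-1$ disks $D_1,\dots,D_{i-1}$, from the top down. Every step strictly between two consecutive $i$-times moves one of them. They are read as last written, and they are transferred in the same order to peg $P-o_i$.
\item[(R2)] The entries pushed on the agenda strictly between two consecutive $i$-times are read as written. At most $i-1$ of them are present at once, and no older entry is popped. If the second time is free, none is left at that time. If it is forced, the orientation at that time is $o_i$, and for $i\geq2$ it is obtained by popping the only entry left.
\item[(R3)] If $i\geq2$, then $D_{i-1}$ moves once between consecutive $i$-times. It moves to peg $P-o_i$, which holds none of $D_1,\dots,D_{i-2}$ at that moment. It lands after a forced time and leaves after a free time. No other step strictly between $i$-times is a beat.
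\end{itemize}
Every run has order $1$, the odd steps being forced. Nothing is required of the steps at free $i$-times. They may involve arbitrary symbols, but they never touch the resting peg.

\begin{lem}\label{lem:order}
Consider an interval of order $i$ on which the errors are less than $\delta_i$. Let $t_0<t_1<\cdots$ be its $i$-times, starting from the first forced one.

{\rm(B)} If step $t_0$ is idle, then all the steps $t_n$ are idle. If $i\geq2$, the beats after $t_0$ are exactly the landings of $D_{i-1}$, one every $2^i$ steps. If $i=1$, all outputs written from $t_0$ on vanish.

{\rm(D)} Otherwise the same disk $D_i$ is moved at $t_0,t_2,t_4,\dots$, and the interval has order $i+1$ from $t_1$ on. If $i\geq2$, the input of $D_{i-1}$ at its landing after $t_{2n}$ is the carry written on $D_i$ at $t_{2n}$.
\end{lem}

\proof Let $P$ be the resting peg at $t_0$. The resting pegs at $t_1,t_2,t_3$ are $P-o_i$, $P-2o_i$ and $P$. In both cases, step $t_0$ pushes a symbol $s$ on peg $P-o_i$: a blank in case (B), a disk $D_i$ in case (D). This peg is not touched at $t_1$. By (R1), only $D_1,\dots,D_{i-1}$ are put on it or taken from it before $t_2$, and none is left there at $t_2$. By Lemma \ref{lem:store}, $s$ is read correctly at $t_2$. It is also read correctly when $D_{i-1}$ lands on it, between $t_0$ and $t_1$, by (R3). At $t_2$ the source peg is $(P-2o_i)+o_i=P-o_i$, whose top is $s$. Likewise, by (R2) and Lemma \ref{lem:store}, a symbol pushed on the agenda at $t_0$ is on top, and is read correctly, at $t_1$.

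In case (B), step $t_1$ thus finds a blank on the agenda and step $t_2$ finds a blank on its source peg. Both are idle, and the landing of $D_{i-1}$ is a beat. The argument restarts from $t_2$.

In case (D), step $t_2$ moves $D_i$ to peg $P$, and the argument restarts from $t_2$. Take $t_1,t_3,\dots$ as the $(i+1)$-times. Call one of them forced if $D_i$ left at the preceding $i$-time. Since $D_i$ alternately leaves and lands, forced and free times alternate. At $t_1$ and at $t_3$, $D_i$ lies just under $D_{i-1}$ on the resting peg. In between, the $i$ disks go from $P-o_i$ to $P=(P-o_i)-o_{i+1}$. When $D_i$ leaves, it pushes $-o_i=o_{i+1}$, which is popped at the next $(i+1)$-time. When it lands, it pushes nothing. Finally, $D_{i-1}$ lands on a disk, so its landing is not a beat. These are (R1--3) for $i+1$. \qed

\noindent$\Box$ Proof of Lemma \ref{lem:standard}. The proof of Lemma \ref{lem:order} applies to the protocol itself, where every symbol is read as written. By induction on $l\leq i$, the whole evolution has order $l$, with $0$ as a free $l$-time. Indeed, at the first forced $l$-time the source peg is the initial resting peg, from which $l-1$ disks have been removed. Its top is the $l$-th disk, in phase leave, if $l<i$, and a blank if $l=i$. So case (D) holds for $l<i$ and case (B) holds for $l=i$. This gives (a), since each peg differs from the resting peg at one of any two consecutive $i$-times.

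For each disk, the sum of its inputs equals $k$ times the sum of the carries written on it, plus the change of its digit. Each carry of $D_l$ is received once by $D_{l-1}$, before the next move of $D_l$, and the carries of $D_1$ are the outputs. In (b) all carries are nonnegative. A disk which has received $n'$ has therefore passed on at least $n'/k-2$, and (b) follows by iteration. In (c), at most one carry is created, at the first move of $D_{i-1}$. It travels up within $2^{i-1}$ steps, and all carries are erased at the following moves. \qed

\subsection{Proof of Proposition \ref{prop:count}}\label{app:count}

{\bf The sensor.} Consider case (B) of Lemma \ref{lem:order}, with $i\geq2$. Just after a beat, $e^{1/\ell}\in[2,4]$. Without errors, $\ell$ would equal $1/\ln(n+\kappa)$ after $n$ more steps, for some $\kappa\in[2,4]$. Since $\psi$ is $1$-Lipschitz, the errors change $\ell$ by at most $2^i\delta_i=\delta16^{-i}$ before the next beat. So $|1/\ell-i\ln2|\leq2$ during the last $2^{i-1}$ steps before that beat. During these steps,
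\begin{equation}\label{bias}
\beta(\ell)\geq8\eta_i,\qquad\hbox{and}\qquad\beta(\ell)\leq e^{2K}2^{-Ki}\ \hbox{ if $i$ is keen}.
\end{equation}
Indeed, $\beta(\ell)\geq e^{-2K}2^{-Ki}$ always, and $\beta(\ell)\geq e^{-2}2^{-i}$ if $i$ is dull.

Suppose that the errors are less than $\eta_i$ during a full load period and the settle period which follows. At the end of the load period,
$$\sigma\leq2\gamma^{2^i-1}-8\eta_i+2\eta_i\leq-5\eta_i.$$
So $\sigma\leq-4\eta_i$ after the beat. This inequality is preserved in settle mode, because $h(-4\eta_i)=-8\eta_i$. Hence the decisive beat is not a tick. It follows that, in case (B), the number of ticks is at most $2$ plus the number of errors of size at least $\eta_i$.

{\bf The induction.} Let $J$ be a subinterval of an interval of order $i$. Let $N_i(J)$ be the sum of the inputs received by $D_{i-1}$ during $J$ or, if $i=1$, the sum of the outputs written during $J$. Put $w_i(r)=\sum_{l\geq i}k^{i-l}{\bf1}_{\{r\geq\eta_l\}}$, so that $w_i(r)={\bf1}_{\{r\geq\eta_i\}}+w_{i+1}(r)/k$. We prove by downward induction on $i$ that
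\begin{equation}\label{induction}
N_i(J)\leq20\Bigl(1+\sum_{t\in J}w_i(|e_t|)\Bigr).
\end{equation}
When $2^i$ exceeds the length of the run, $N_i(J)\leq1$ and there is nothing to prove.

Let $n_i$ be the number of steps of $J$ with $|e_t|\geq\eta_i$. Remove from $J$ the steps with $|e_t|\geq\delta_i$. There are at most $n_i$ of them, and each contributes at most $1$. This leaves at most $1+n_i$ intervals $J'$, to each of which Lemma \ref{lem:order} applies. The steps of $J'$ before its first forced time contribute at most $1$. In case (B), $N_i(J')$ is thus at most $3$ plus the number of errors of size at least $\eta_i$ in $J'$.

In case (D), the terms of $N_i(J')$ from $t_0$ on are the carries written on $D_i$, except perhaps the last one. The digit of $D_i$ changes by at most $k+1$ in total. So the sum of these carries is at most $2$ plus $k^{-1}$ times the sum of the inputs of $D_i$. Let $J''$ be the part of $J'$ from $t_1$ on. It has order $i+1$, and
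$$N_i(J')\leq5+N_{i+1}(J'')/k.$$
Summing over $J'$ and using \eqref{induction} for $i+1$, we get
$$N_i(J)\leq(1+n_i)\Bigl(5+\frac{20}k\Bigr)+2n_i+\frac{20}k\sum_{t\in J}w_{i+1}(|e_t|),$$
which implies \eqref{induction}. The case $i=1$, together with $\out(y_0)\leq1$, is the proposition. \qed

\subsection{Proof of Lemma \ref{lem:keen}}\label{app:keen}

Here $\sqrt\eps=2^{-Ki}$, $2^i=\eps^{-1/40}$ and $\delta_i=\delta\eps^{1/8}$. The values $y_t$ at the successive crossings form a Markov chain. We use two facts on its errors $e_t=y_{t+1}-F(y_t)$, both conditional on the past and uniform in $y_t$. First, by Gronwall's lemma,
\begin{equation}\label{gauss}
\P\{|e_t|>r\sqrt\eps\}\leq Ce^{-cr^2}.
\end{equation}
Second, by the first order expansion of \eqref{sde} in $\sqrt\eps$ \cite[Chapter 2, \S2]{FW}, $e_t/\sqrt\eps$ is asymptotically a centered Gaussian vector. Its $\sigma$-component has variance between $\frac12$ and $C$, since $y$ has no drift while $\theta\in[\frac12,1]$. So, for every $R$, there is $c_R>0$ such that for small $\eps$ this component of $e_t$ exceeds $R\sqrt\eps$ with probability at least $c_R$. The same holds for its opposite.

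Say that step $t$ is a {\it failure} if $|e_t|>\eps^{1/5}$, or if it is decisive and $|\sigma|<\frac13$. By \eqref{gauss}, the first kind of failure occurs in $N$ steps with vanishing probability.

{\bf Before the first failure.} We check by induction on $t$ that $y_t$ is in the core and reads the configuration of the protocol fed with the same ticks. Let $\xi_t$ be the difference between a register and the exact one, and let $H_t$ be the number of pushes minus the number of pops on that stack. Then $\xi_{t+1}=16^{H_t-H_{t+1}}\xi_t+O(\eps^{1/5})$. Blanks are never popped, so Lemma \ref{lem:standard}(a) gives $H_t-H_s\geq\lfloor(t-s)2^{-i}\rfloor-i$. Hence
$$|\xi_t|\leq C\,32^i\eps^{1/5}\longrightarrow0.$$
An exact register is within $\frac1{15}$ of the code of its top symbol, so the registers satisfy the conditions of the core. The bounds on $q$, $\ell$ and $|\sigma|$ follow at once from the update rules. In particular beats occur every $2^i$ steps, and \eqref{bias} holds.

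{\bf Settle periods.} Fix $R$ so large that $\sum_{n\geq0}C\exp(-cR^2(3/2)^{2n}/4)\leq\frac12$. Suppose that $\sigma\geq-R'\sqrt\eps$ in settle mode, for a constant $R'$. With probability at least $c_{2R'+R}$, we have $\sigma\geq R\sqrt\eps$ after one step. By \eqref{gauss}, with probability at least $\frac12$ the $n$-th following error is at most $\frac R2(\frac32)^n\sqrt\eps$ for all $n\geq0$. Since $h(\sigma)\geq\min(2\sigma,\frac12)$ for $\sigma\geq0$, the lower bound on $\sigma$ is then multiplied by $\frac32$ at each step, until $\sigma\geq\frac14$. This takes at most $C\ln(1/\eps)$ steps. Afterwards $\sigma\geq\frac13$ until the end of the period, unless a failure of the first kind occurs. The same holds with the signs reversed.

Taking $R'=0$ and repeating the attempt, we see that a given settle period produces a first failure of the second kind with probability at most $\exp(-c2^i/\ln(1/\eps))$. Since $N$ is a power of $1/\eps$, the probability of any failure in $N$ steps tends to zero.

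{\bf Ticks.} At the end of a full load period, $\sigma$ is the sum of three terms. They are its initial value times $\gamma^{2^i-1}$, a geometrically weighted sum of the $-\beta(\ell)$, and a geometrically weighted sum of errors. As $i$ is keen, \eqref{bias} shows that the first two are $O(2^{-Ki})=O(\sqrt\eps)$. By \eqref{gauss}, the third has mean absolute value $O(\sqrt\eps)$. So, with probability at least $\frac12$, the settle period starts from $\sigma\geq-R'\sqrt\eps$ for a constant $R'$, unless a failure has occurred.

Thus each cycle of $2^{i+1}$ steps produces a tick or a failure with conditional probability at least some constant $p>0$. By Azuma's inequality, with probability tending to one there is no failure and there are at least $pN2^{-i-2}$ ticks in $N$ steps. This exceeds $(M+5)k^{i-1}$ if the constant in $N$ is large. Lemma \ref{lem:standard}(b) completes the proof. \qed

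{\small
\begin{thebibliography}{99}

\bibitem{BC} Bernard, P., Contreras, G.: A generic property of families of Lagrangian systems. {\it Ann. of Math.} {\bf167}, 1099--1108, 2008.

\bibitem{BR} Bouchet, F., Reygner, J.: Generalisation of the Eyring--Kramers transition rate formula to irreversible diffusion processes. {\it Ann. Henri Poincar\'e} {\bf17}, 3499--3532, 2016.

\bibitem{CH} Chazottes, J.-R., Hochman, M.: On the zero-temperature limit of Gibbs states. {\it Comm. Math. Phys.} {\bf297}, 265--281, 2010.

\bibitem{CDS} Comets, F., Delarue, F., Schott, R.: Large deviations analysis for distributed algorithms in an ergodic Markovian environment. arXiv:0712.2676, 2007.

\bibitem{DZ} Dembo, A., Zeitouni, O.: Large deviations techniques and applications. Second edition. Springer, New York, 1998.

\bibitem{FFR} Fathi, A., Figalli, A., Rifford, L.: On the Hausdorff dimension of the Mather quotient. {\it Comm. Pure Appl. Math.} {\bf62}, 445--500, 2009.

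\bibitem{FW} Freidlin, M., Wentzell, A.D.: Random perturbations of dynamical systems. Springer, New York, 1984.

\bibitem{Gacs} G\'acs, P.: Reliable computation with cellular automata. {\it J. Comput. System Sci.} {\bf32}, 15--78, 1986.

\bibitem{Hirsch} Hirsch, M.W.: Differential topology. Springer, New York, 1976.

\bibitem{LMN} Le Peutrec, D., Michel, L., Nectoux, B.: Eyring--Kramers formula for the mean exit time of non-Gibbsian elliptic processes: the non characteristic boundary case. arXiv:2509.17678, 2025.

\bibitem{Maier} Maier, R.: Colliding stacks: a large deviations analysis. {\it Random Structures Algorithms} {\bf2}, 379--420, 1991.

\bibitem{M03} Mather, J.N.: Total disconnectedness of the quotient Aubry set in low dimensions. {\it Comm. Pure Appl. Math.} {\bf56}, 1178--1183, 2003.

\bibitem{M04} Mather, J.N.: Examples of Aubry sets. {\it Ergodic Theory Dynam. Systems} {\bf24}, 1667--1723, 2004.

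\bibitem{Moore} Moore, C.: Unpredictability and undecidability in dynamical systems. {\it Phys. Rev. Lett.} {\bf64}, 2354--2357, 1990.

\bibitem{Pu} Puhalskii, A.: Large deviation limits of invariant measures. {\it Stoch. Dyn.}, 2023.

\bibitem{SS} Schneider, H., Schneider, M.H.: Max-balancing weighted directed graphs and matrix scaling. {\it Math. Oper. Res.} {\bf16}, 208--222, 1991.

\bibitem{Wh} Whitney, H.: A function not constant on a connected set of critical points. {\it Duke Math. J.} {\bf1}, 514--517, 1935.

\end{thebibliography}}
\end{document}
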